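\documentclass[12pt, reqno]{amsart}

\usepackage{amsmath,amssymb,amsfonts,amsthm,mathtools,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\e}{\varepsilon}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}

\numberwithin{equation}{section}
\begin{document}

\title[Stability for the Hausdorff--Young inequality]{Strong-form stability for the Hausdorff--Young inequality on nilpotent Lie groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
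We prove sharp quantitative stability for the Hausdorff--Young inequality on every simply connected nilpotent Lie group, and for the Weyl transform, for all $p\in(1,2)$. The deficit of a function is comparable, from above and below, to a quadratic distance to a Gaussian plus the squared curvature of that Gaussian. The constants depend only on $p$ and the dimension.
\end{abstract}

\maketitle

\section{Introduction}

The Hausdorff--Young inequality turns integrability of a function into integrability of its Fourier transform. Fix $p\in(1,2)$ and let $q=p/(p-1)$. Babenko \cite{Babenko} and Beckner \cite{Beckner} showed that the norm of the Fourier transform from $L^p(\R^d)$ to $L^q(\R^d)$ is $B_p^d$, where $B_p=p^{1/2p}q^{-1/2q}$, and Lieb \cite{Lieb} showed that only Gaussians attain it. Kunze \cite{Kunze} extended the inequality to unimodular groups, where the Fourier transform is an operator and its size is measured by a trace.

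We study this inequality on nilpotent groups, and we allow a twist so as to include the Weyl transform. A \emph{structure} on $\R^d$ is a pair $b=(c,\omega)$, where $c=[\cdot,\cdot]$ is a nilpotent Lie bracket and $\omega$ is a real $2$-cocycle for it. We set
\[
|b|^2=|c|^2+|\omega|^2=\sum_{i,j}|[e_i,e_j]|^2+\sum_{i,j}\omega(e_i,e_j)^2 .
\]
Give $\R^d\oplus\R$ the bracket $([x,y],\omega(x,y))$. The Baker--Campbell--Hausdorff formula yields a product $(x,0)(y,0)=(xy,\beta(x,y))$, polynomial in $x$, $y$ and $b$. The law $xy$ makes $\R^d$ a group with $x^{-1}=-x$ and with Lebesgue measure as Haar measure. Define
\[
\lambda(x)\psi(y)=e^{i\beta(x,x^{-1}y)}\psi(x^{-1}y),\qquad \lambda(f)=\int f(x)\lambda(x)\,dx,\qquad f*g=\lambda(f)g .
\]
The unitaries $\lambda(x)$ generate a von Neumann algebra $\M$ on $L^2(\R^d)$, which carries the Plancherel trace $\tau(\lambda(f)^*\lambda(g))=\int\bar fg$. We write $\|u\|_r=\tau(|u|^r)^{1/r}$; see \cite{PisierXu} for these norms. Interpolation gives $\|\lambda(f)\|_q\le\|f\|_p$, and the sharp form of this inequality is
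\begin{equation}\label{HY}
\|\lambda(f)\|_q\le B_p^d\,\|f\|_p .
\end{equation}
When $\omega=0$, this is the Hausdorff--Young inequality on an arbitrary simply connected nilpotent Lie group. When $c=0$ and $\omega$ is $2\pi$ times the standard symplectic form, the left-hand side is the Schatten norm of the Weyl transform of $f$. We define the \emph{deficit} of $f\neq0$ by
\[
\delta(f)=1-\frac{\|\lambda(f)\|_q^p}{B_p^{dp}\|f\|_p^p}\,,
\]
and we add a subscript $b$ to any of these objects when the structure varies.

Klein and Russo \cite{KleinRusso} proved \eqref{HY} for Heisenberg groups and for the Weyl transform when $q$ is an even integer, and found that extremal functions need not exist. Cowling, Martini, M\"uller and Parcet \cite{CMMP} showed that the constant cannot be smaller than $B_p^d$ on any Lie group. The remaining exponents were settled only recently, by Qiu and Xiong \cite{QiuXiong} for quantum Euclidean spaces and Heisenberg groups, and by Wu and Yang \cite{WuYang} for a class of groups that contains all the simply connected nilpotent ones.

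The stability problem asks which functions have small deficit. For $b=0$, Christ \cite{ChristHY} proved that the deficit controls the squared $L^p$ distance to the Gaussians. In the noncommutative setting, the closest results that we know concern Young's convolution inequality. Christ \cite{ChristHeis} described its near-extremizers on Heisenberg groups, and O'Neill \cite{ONeill1,ONeill2} gave quantitative estimates there and for twisted convolution. The norm $\|\lambda(f)\|_q$ is a convolution integral only for even $q$, and we are not aware of a stability estimate for \eqref{HY} at other exponents on any nonabelian nilpotent group. Here we solve the problem for every structure and every $p\in(1,2)$.

Since there may be no extremals, the notion of distance must also record how noncommutative the group looks from a given Gaussian. Let $\gamma_t(x)=(4\pi t)^{-d/2}e^{-|x|^2/4t}$ and $\gamma=\gamma_1$. A \emph{frame} is a tuple $\theta=(a,z,\xi,M)$ with $a\in\C\setminus\{0\}$, $z,\xi\in\R^d$ and $M\in GL_d(\R)$. It acts on functions by
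\[
\theta h=a\,\lambda(z)\big[(e^{i\xi\cdot x}h)\circ M^{-1}\big],
\]
and it determines a new structure $b_\theta=(c_\theta,\omega_\theta)$ by
\[
[x,y]_\theta=M^{-1}[Mx,My],\qquad \omega_\theta(x,y)=\omega(Mx,My)-\xi\cdot[x,y]_\theta .
\]
We call $\theta\gamma$ a \emph{Gaussian} and $|b_\theta|$ its \emph{curvature}. Indeed, $-\frac14|c_\theta|^2$ is the scalar curvature of the left-invariant metric in which the vectors $Me_j$ are orthonormal. With
\[
\D(f,g)=\int\frac{|f-g|^2}{(|f|+|g|)^{2-p}}\,dx,
\]
we define the \emph{asymmetry} and the \emph{strong asymmetry} of $f$ by
\[
A(f)=\inf_\theta\Big\{\frac{\|f-\theta\gamma\|_p}{\|f\|_p}+|b_\theta|\Big\},\qquad
\A(f)=\inf_\theta\Big\{\frac{\D(f,\theta\gamma)}{\|f\|_p^p}+|b_\theta|^2\Big\}.
\]

Our first result reduces the control of $\D$ to that of a much weaker, smoothing norm. From now on, $\alpha=q/2-1$.

\begin{theorem}\label{Reduction}
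Fix $d\ge1$ and $p\in(1,2)$. There are positive constants $\rho_0(d,p)$ and $C(d,p)$ with the following property. If $|b|+\|f-\gamma\|_p+\|g-\gamma\|_p\le\rho_0$, then
\[
\D(f,g)\le C\Big(\delta(f)+\delta(g)+\|\gamma_\alpha*(f-g)\|_2^2+\|(f-g)*\gamma_\alpha\|_2^2\Big).
\]
\end{theorem}

Combining it with a second variation and a monotone flow, we obtain our main result, which has no smallness assumption.

\begin{theorem}\label{Main}
Fix $d\ge1$ and $p\in(1,2)$. There is a constant $C(d,p)$ such that, for every structure on $\R^d$ and every nonzero $f\in L^p(\R^d)$,
\begin{equation}\label{twosided}
C^{-1}\A(f)\le\delta(f)\le C\,\A(f).
\end{equation}
\end{theorem}

\begin{corollary}\label{Cor}
In the setting of Theorem~\ref{Main}, we have
\begin{equation}\label{stab}
A(f)^2\le C\,\delta(f).
\end{equation}
For each structure, the exponent $2$ is the smallest possible. Equality in \eqref{HY} is attained by a nonzero function if and only if $b=0$.
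\end{corollary}

The case $b=0$ of \eqref{stab} is Christ's theorem, which we do not use. Our constants come from a compactness argument and are not explicit.

The proof of Theorem~\ref{Reduction} follows an idea of Neumayer \cite{Neumayer}, who in turn credits Hynd and Seuffert \cite{HyndSeuffert}. To upgrade a weak stability estimate for the Sobolev inequality, she applies Clarkson's inequality to a function and an extremal, and then the sharp inequality to their midpoint. We replace the extremal by an arbitrary competitor $g$, at the price of its deficit. We also estimate the loss on the Fourier side by a quadratic form that is compact, which is what preserves the sharp exponent.

The other ingredients have their own history. The local analysis is modeled on that of Bianchi and Egnell \cite{BianchiEgnell}, with the Hermite diagonalization of \cite{Beckner,ChristHY} and a weighted quadratic remainder as in Figalli and Zhang \cite{FigalliZhang}. Flows that are monotone for the Hausdorff--Young inequality appear in Janson's work \cite{Janson} and, in the noncommutative setting, in \cite{QiuXiong}. We use a random version, which is Eldan's stochastic localization \cite{Eldan}. Passing from local to global stability by stopping a flow is a device of Christ \cite{ChristRS} and of Dolbeault, Esteban, Figalli, Frank and Loss \cite{DEFFL}. Stability for the related Brascamp--Lieb inequalities, including cases without extremals, is studied in \cite{BennettChrist,AmmariFigalli}.

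\section{Proofs of Theorems~\ref{Reduction} and \ref{Main} and Corollary~\ref{Cor}}

Unless stated otherwise, constants depend only on $d$ and $p$. We begin with the invariances of the problem. The map $(x,s)\mapsto(Mx,s+\xi\cdot x)$ is an isomorphism from the central extension defined by $b_\theta$ onto the one defined by $b$. Hence the operator $Sh=(e^{i\xi\cdot x}h)\circ M^{-1}$ satisfies
\[
S\lambda_{b_\theta}(x)=e^{i\xi\cdot x}\lambda_b(Mx)S .
\]
It follows that compositions and inverses of frames are frames. It also follows that $\|\lambda_b(\theta h)\|_q$ and $\|\theta h\|_p$ are obtained from $\|\lambda_{b_\theta}(h)\|_q$ and $\|h\|_p$ by the same factor $|a||\det M|^{1/p}$. Therefore
\begin{equation}\label{invariance}
\delta_b(\theta h)=\delta_{b_\theta}(h),\qquad A_b(\theta h)=A_{b_\theta}(h),\qquad \A_b(\theta h)=\A_{b_\theta}(h).
\end{equation}

The form of Clarkson's inequality that we need is
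\begin{equation}\label{clarkson}
\Big\|\frac{f+g}2\Big\|_p^p+\frac{p(p-1)}8\,\D(f,g)\le\frac12\|f\|_p^p+\frac12\|g\|_p^p .
\end{equation}
It holds because the Hessian of $|\cdot|^p$ on the segment between $z,w\in\C$ is at least $p(p-1)(|z|+|w|)^{p-2}$. Next, $\D(f,g)\le\|f-g\|_p^p$, while H\"older's inequality gives, for any measurable set $\Omega$,
\begin{equation}\label{holder}
\|f-g\|_{L^p(\Omega)}^2\le\D(f,g)\,\big\||f|+|g|\big\|_{L^p(\Omega)}^{2-p}.
\end{equation}
Taking $\xi=0$ and letting $a$ and $M=rI$ tend to zero, we see that $A\le1$ and $\A\le1$. Consequently
\begin{equation}\label{compare}
A(f)^2\le C\A(f),\qquad \A(f)\le CA(f)^p .
\end{equation}
Note also that $A_b(f)$ is a $1$-Lipschitz function of $f/\|f\|_p$.

We now state two propositions, whose proofs occupy the later sections. After a rotation, which is a frame, any nilpotent bracket takes its values in $\{x_1=0\}$.

\begin{proposition}\label{Flow}
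Suppose that $c$ takes values in $\{x_1=0\}\cong\R^{d-1}$, and let $b'$ be the restriction of $b$ to this hyperplane. For each nonzero $f\in C_c(\R^d)$, there are a continuous adapted random path $(f_t)_{t\ge0}$ in $L^p(\R^d)\setminus\{0\}$ with $f_0=f$, and a random nonzero $f'\in L^p(\R^{d-1})$, such that:
\begin{enumerate}
\item[(i)] $\mathbb E\,\delta_b(f_T)\le\delta_b(f)$ for every bounded stopping time $T$;
\item[(ii)] almost surely, $\delta_b(f_t)\to\delta_{b'}(f')$ and $\limsup A_b(f_t)\le A_{b'}(f')$ as $t\to\infty$.
\end{enumerate}
\end{proposition}

Since $\delta$ is bounded, this gives $\delta_b(f)\ge\mathbb E\,\delta_{b'}(f')$. In dimension zero, $\delta=A=\A=0$. Thus \eqref{HY} holds for every structure, by induction and density.

For the second proposition, let $N_b(f)=\|\lambda_b(f)\|_q^q$. Put $E_0=\|\gamma\|_p^p$ and $N_0=\gamma_q(0)$, so that $N_0$ is the value of $N_b(\gamma)$ at $b=0$. Set
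\[
\Lambda_b(f)=B_p^{-dp}\|\lambda_b(f)\|_q^p=E_0\Big(\frac{N_b(f)}{N_0}\Big)^{p/q},\qquad
\ell(\phi)=\re\int\frac{\gamma^{p-1}\phi}{E_0}=\re\int\frac{\gamma_{q-1}\phi}{N_0}.
\]
The inequality $|1+h|^p\le1+p\re h+C\min\{|h|^2,|h|^p\}$ shows that
\begin{equation}\label{Lpupper}
\|\gamma+\phi\|_p^p\le E_0\big(1+p\,\ell(\phi)\big)+C\D(\gamma+\phi,\gamma).
\end{equation}
Given $K>0$, we write $\phi^L=\gamma_\alpha*\phi$ and $\phi^R=\phi*\gamma_\alpha$, and define
\[
H_b(\phi)=\frac q4\big(\|\phi^L\|_2^2+\|\phi^R\|_2^2\big)+\frac{q-2}2\re\int\phi^L(x)\phi^L(-x)\,dx+K\|\phi^L-\phi^R\|_2^2 .
\]
By Young's inequality, $\|\phi^L\|_2+\|\phi^R\|_2\le C\|\phi\|_p$.

\begin{proposition}\label{Expansion}
The functional $N_b$ is convex and $C^2$ on $L^1\cap L^2$. There are $K,\eta>0$ such that, whenever $|b|\le1$, $h,\phi\in L^1\cap L^2$ and $\|h-\gamma\|_p\le1$,
\begin{gather}
\delta_b(\gamma)=\frac{2-p}{24p}\big(|c|^2+2q|\omega|^2\big)+O(|b|^3),\label{value}\\
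\big|N_b'(\gamma)[\phi]-qN_0\,\ell(\phi)\big|\le C|b|^2\|\phi\|_p,\label{first}\\
N_b''(h)[\phi]\le qH_b(\phi)+C\big(|b|+\|h-\gamma\|_p\big)^\eta\|\phi\|_p^2 .\label{second}
\end{gather}
\end{proposition}

Here $N''(h)[\phi]$ is the second derivative in the direction $\phi$. The inequalities obtained by integrating \eqref{first} and \eqref{second} along segments extend to $L^p$ by density.

\begin{proof}[Proof of Theorem~\ref{Reduction}]
Let $m=(f+g)/2$. We use \eqref{clarkson}, then \eqref{HY} for the function $m$, and then the identity $\|f\|_p^p=\Lambda_b(f)+\delta(f)\|f\|_p^p$ for $f$ and $g$. This gives
\[
\frac{p(p-1)}8\,\D(f,g)\le C\big(\delta(f)+\delta(g)\big)+\Big[\frac{\Lambda_b(f)+\Lambda_b(g)}2-\Lambda_b(m)\Big].
\]
If $\rho_0$ is small, then $N_b(m)\ge N_0/2$ by \eqref{value}. By the concavity of $t\mapsto t^{p/q}$ and by \eqref{second}, the bracket is at most
\[
C\Big(\frac{N_b(f)+N_b(g)}2-N_b(m)\Big)\le C\,|H_b(f-g)|+C\rho_0^\eta\|f-g\|_p^2 .
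\]
For small $\rho_0$, \eqref{holder} lets us absorb the last term into the left-hand side. Since $|H_b(\phi)|\le C(\|\phi^L\|_2^2+\|\phi^R\|_2^2)$, the theorem follows.
\end{proof}

Before proving Theorem~\ref{Main}, we recall the second variation at $b=0$. In this case $\lambda(\phi)$ is equivalent to multiplication by $\hat\phi(\xi)=\int e^{i\xi\cdot x}\phi\,dx$, and $\tau$ is integration against $(2\pi)^{-d}d\xi$. Let $\mu$ and $\nu$ be the probability measures proportional to $\gamma^p\,dx$ and $\hat\gamma^q\,d\xi$. For $h\in L^2(\mu)$, put $\mathcal Th=\widehat{\gamma h}/\hat\gamma$ and
\[
Q(h)=\int\big[(p-1)(\re h)^2+(\im h)^2\big]d\mu-\frac{H_0(\gamma h)}{N_0}+(q-p)\,\ell(\gamma h)^2 .
\]
By Plancherel's theorem,
\[
H_0(\gamma h)=N_0\int\big[(q-1)(\re\mathcal Th)^2+(\im\mathcal Th)^2\big]d\nu .
\]
Let $r=\sqrt{p-1}$, so that $q-1=r^{-2}$. The operator $\mathcal T$ sends $e^{z\cdot x-z\cdot z/p}$ to $e^{2iz\cdot\xi+z\cdot z/q}$. Hence it sends each orthonormal Hermite polynomial of degree $k$ for $\mu$ to $(ir)^k$ times the corresponding one for $\nu$. If $a_k$ and $b_k$ are the squared $L^2(\mu)$ norms of the degree $k$ components of $\re h$ and $\im h$, we find that
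\[
Q(h)=\sum_{k\text{ odd}}(1-r^{2k-2})(r^2a_k+b_k)+\sum_{k\ge2\text{ even}}\big[r^2(1-r^{2k-4})a_k+(1-r^{2k})b_k\big].
\]
Thus $Q\ge0$, and $Q(h)=0$ only if
\begin{equation}\label{kernel}
h(x)=h_0+h_1\cdot x+x\cdot\Sigma x,\qquad h_0\in\C,\ h_1\in\C^d,\ \Sigma\text{ real symmetric}.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{Main}]
\emph{Step 1: the upper bound.} Since $\delta\le1$, by \eqref{invariance} and \eqref{holder} it suffices to show that $\delta_b(f)\le C(\D(f,\gamma)+|b|^2)$ when the right-hand side is small. Let $\phi=f-\gamma$. Convexity, \eqref{value} and \eqref{first} give $N_b(f)\ge N_0(1+q\ell(\phi)-C|b|^2)$. Hence
\[
\Lambda_b(f)\ge E_0\big(1+p\,\ell(\phi)-C|b|^2-C\|\phi\|_p^2\big).
\]
We subtract this from \eqref{Lpupper} and apply \eqref{holder}.

\smallskip
\emph{Step 2: there is $\e_0>0$ such that $\A(f)\le C\delta(f)$ whenever $A(f)\le\e_0$.} Suppose not. By \eqref{compare}, there are structures $b_j$ and functions $f_j$ with $0<\A_{b_j}(f_j)\to0$ and $\delta_{b_j}(f_j)=o(\A_{b_j}(f_j))$. Using \eqref{invariance} to pass to nearly optimal frames, we may assume that $f_j\to\gamma$ in $L^p$ and that
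\begin{equation}\label{eps}
0<\e_j^2:=\D(f_j,\gamma)+|b_j|^2\le C\A_{b_j}(f_j),\qquad\delta_{b_j}(f_j)=o(\e_j^2).
\end{equation}
Let $\phi_j=(f_j-\gamma)/\e_j$. By \eqref{holder}, the $\phi_j$ are bounded in $L^p$, and $\sup_j\|\phi_j\|_{L^p(\{|x|>R\})}\to0$ as $R\to\infty$. Along a subsequence, $\phi_j\rightharpoonup\phi$ in $L^p$, $f_j\to\gamma$ almost everywhere, and $|b_j|/\e_j\to\kappa$. Write $\phi=\gamma h$.

We first claim that, with convolutions taken in the structure $b_j$,
\begin{equation}\label{compact}
\gamma_\alpha*\phi_j\ \text{ and }\ \phi_j*\gamma_\alpha\ \text{ converge in $L^2$ to the Euclidean convolution }\gamma_\alpha*\phi .
\end{equation}
The part of $\phi_j$ in $\{|x|>R\}$ makes a uniformly small contribution, by Young's inequality. The remaining part is integrated against the twisted translates of $\gamma_\alpha$ by points of $\{|x|\le R\}$. These form continuous $L^2$-valued functions on that ball, which converge uniformly as $b_j\to0$. The associated operators from $L^p$ to $L^2$ are therefore compact and converge in norm, which proves \eqref{compact}. In particular, $H_{b_j}(\phi_j)\to H_0(\phi)$.

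Proposition~\ref{Expansion} now gives
\[
N_{b_j}(f_j)\le N_{b_j}(\gamma)+qN_0\e_j\ell(\phi_j)+\frac q2\e_j^2H_0(\phi)+o(\e_j^2).
\]
Raising this to the power $p/q$, we obtain
\begin{equation}\label{Fourierside}
\frac{\Lambda_{b_j}(f_j)}{E_0}\le1-\delta_{b_j}(\gamma)+p\e_j\ell(\phi_j)+\frac p2\e_j^2\Big[\frac{H_0(\phi)}{N_0}-(q-p)\ell(\phi)^2\Big]+o(\e_j^2).
\end{equation}
On the other hand,
\begin{equation}\label{Lpside}
\liminf_{j\to\infty}\frac1{\e_j^2}\Big[\frac{\|f_j\|_p^p}{E_0}-1-p\e_j\ell(\phi_j)\Big]\ge\frac p2\int\big[(p-1)(\re h)^2+(\im h)^2\big]d\mu .
\end{equation}
Indeed, the bracket is the integral of a nonnegative Taylor remainder. On a compact set where $f_j\to\gamma$ uniformly, the $\phi_j$ are eventually bounded in $L^2$ and the Hessians of $|\cdot|^p$ in this remainder converge uniformly, so weak lower semicontinuity applies there. By Egorov's theorem, such sets exhaust $\R^d$ up to a null set. This proves \eqref{Lpside}. Its left-hand side is finite by \eqref{Lpupper}, so $h\in L^2(\mu)$.

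Subtracting \eqref{Fourierside} from \eqref{Lpside} and using \eqref{value} and \eqref{eps}, we get
\[
0\ge\frac p2\,Q(h)+\frac{2-p}{24p}\,\kappa^2 .
\]
So $\kappa=0$ and $h$ has the form \eqref{kernel}. Consider the frames
\[
\theta_j=\big(1+\e_jh_0,\ 2\e_j\re h_1,\ \e_j\im h_1,\ I+2\e_j\Sigma\big),
\]
and let $g_j=\theta_j\gamma$, formed in the structure $b_j$. The group law is polynomial and $b_j\to0$, so Taylor's formula gives $g_j=\gamma+\e_j\phi+o(\e_j)$ in $L^p$. The curvature of $g_j$ is at most $C|b_j|=o(\e_j)$, and hence $\delta_{b_j}(g_j)=o(\e_j^2)$ by \eqref{invariance} and \eqref{value}. Also, \eqref{compact} applied to $\phi_j-\phi$ shows that $\gamma_\alpha*(f_j-g_j)$ and $(f_j-g_j)*\gamma_\alpha$ are $o(\e_j)$ in $L^2$. Theorem~\ref{Reduction} then yields $\D(f_j,g_j)=o(\e_j^2)$. Thus $\A_{b_j}(f_j)=o(\e_j^2)$, which contradicts \eqref{eps}.

\smallskip
\emph{Step 3: the lower bound in general.} We use induction on $d$, the case $d=0$ being trivial. Since $\A\le1$, it remains to show that $\delta(f)\ge1/C$ when $A(f)>\e_0$. By continuity and \eqref{invariance}, we may assume that $f\in C_c$ and that Proposition~\ref{Flow} applies. Let
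\[
T=\inf\{t\ge0:A_b(f_t)\le\e_0\}.
\]
If $T<\infty$, then $A_b(f_T)=\e_0$ by continuity, so $\delta_b(f_T)\ge\e_0^2/C$ by Step 2 and \eqref{compare}. If $T=\infty$, then $A_{b'}(f')\ge\e_0$, so $\lim\delta_b(f_t)=\delta_{b'}(f')\ge\e_0^2/C$ by the induction hypothesis and \eqref{compare}. Dominated convergence now gives
\[
\delta_b(f)\ge\lim_{t\to\infty}\mathbb E\,\delta_b(f_{T\wedge t})\ge\e_0^2/C. \qedhere
\]
\end{proof}

\begin{proof}[Proof of Corollary~\ref{Cor}]
Estimate \eqref{stab} follows from \eqref{twosided} and \eqref{compare}. To see that it is sharp, fix a real radial $h\in C_c^\infty(\{1<|x|<2\})$ with $h\ne0$. For small $\e$, the function $f_\e=\gamma(1+\e h)$ is positive and radially decreasing. Choose a frame with $|b_\theta|\le\e$. Then $\delta_b(\theta f_\e)\le C\e^2$ by \eqref{twosided}. The symmetric decreasing rearrangement is an $L^p$ contraction, and it maps the modulus of every Gaussian to some $a\gamma_t$ with $a,t>0$. Therefore
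\[
A_b(\theta f_\e)\ge\inf_{a,t>0}\|f_\e-a\gamma_t\|_p/\|f_\e\|_p .
\]
If $\|f_\e-a\gamma_t\|_p$ is small, then $(a,t)$ is close to $(1,1)$. Comparing the two functions on the unit ball, where $f_\e=\gamma$, gives $|a-1|+|t-1|\le C\|f_\e-a\gamma_t\|_p$. Hence $\e\|\gamma h\|_p\le C\|f_\e-a\gamma_t\|_p$, and $A_b(\theta f_\e)$ is bounded below by a positive multiple of $\e$.

If $b=0$, then $\gamma$ is extremal. Conversely, if $\delta(f)=0$, there are frames $\theta_j=(a_j,z_j,\xi_j,M_j)$ with $\theta_j\gamma\to f$ in $L^p$ and $|b_{\theta_j}|\to0$. Let $Z$ have law $\mu$. The group products $z_j(M_jZ)$ have densities proportional to $|\theta_j\gamma|^p$, and these converge in $L^1$. Since $Z$ is symmetric, the variables $2M_jZ=(z_j(-M_jZ))^{-1}(z_j(M_jZ))$ are tight, so the $M_j$ are bounded. Uniform integrability of the densities keeps $|\det M_j|$ away from zero. Thus $c_{\theta_j}\to0$ forces $c=0$, and then $\omega_{\theta_j}\to0$ forces $\omega=0$.
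\end{proof}

\section{Gaussian localization}

Both propositions rest on the following lemma, which we prove in Section~\ref{sec:operators}. Let $\E=L^2(\M)\cap L^\infty(\M)$, viewed as a real Banach space, and let $N(w)=\|w\|_q^q$.

\begin{lemma}\label{Operators}
The functional $N$ is convex and $C^2$ on $\E$, with $N'(u)[v]=q\re\tau(u^{q-1}v)$ when $u\ge0$. For $w,v\in\E$ with $w\neq0$,
\begin{equation}\label{complexconvex}
N''(w)[v]-(p-1)N''(w)[iv]\ge\frac{q-p}q\,\frac{N'(w)[v]^2}{N(w)} .
\end{equation}
Moreover, there are $K,\eta>0$ depending only on $p$ such that, for $u,w,v\in\E$ with $u\ge0$ and $\|u\|_q,\|w\|_q\le R$,
\begin{equation}\label{hessian}
N''(w)[v]\le q\,\mathcal H_u(v)+C(p,R)\|w-u\|_q^\eta\|v\|_q^2,
\end{equation}
where
\[
\mathcal H_u(v)=\frac q4\big(\|u^\alpha v\|_2^2+\|vu^\alpha\|_2^2\big)+\frac{q-2}2\re\tau\big((u^\alpha v)^2\big)+K\|u^\alpha v-vu^\alpha\|_2^2 .
\]
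\end{lemma}

\begin{proof}[Proof of Proposition~\ref{Flow}]
Normalize $\|f\|_p=1$. For $z\in\C$ and $t\ge0$, let
\[
f_{z,t}=f\,e^{(zx_1-tx_1^2/2)/p},\qquad w(z,t)=\lambda(f_{z,t}).
\]
The map $w$ is smooth with values in $\E\setminus\{0\}$, is holomorphic in $z$, and satisfies $w_t=-\frac p2w_{zz}$. Modulation in the $x_1$ direction leaves $b$ unchanged, so $N(w(z,t))$ does not depend on $\im z$. Differentiating twice in $\im z$ gives $N'(w)[w_{zz}]=N''(w)[iw_z]$. For real $y$, the function $n(y,t)=N(w(y,t))$ therefore satisfies
\[
n_t+\tfrac12n_{yy}=\tfrac12\big(N''(w)[w_z]-(p-1)N''(w)[iw_z]\big)\ge\frac{q-p}{2q}\,\frac{n_y^2}n
\]
by \eqref{complexconvex}. Equivalently, $U(y,t)=\Lambda_b(f_{y,t})$ satisfies $U_t+\frac12U_{yy}\ge0$.

Let $B$ be a standard Brownian motion. Since $f$ has compact support, $U(y,t)\le Ce^{R|y|}$ for some $R$. By It\^o's formula, $U(B_t,t)$ is a submartingale. Let $\zeta$ be independent of $B$ and distributed as $x_1$ under $|f|^pdx$. Set $Y_t=t\zeta+B_t$ and $f_t=f_{Y_t,t}$, and use the filtration generated by $Y$. By the Cameron--Martin formula, the law of $Y$ up to time $t$ has density $\|f_{B_t,t}\|_p^p$ with respect to the law of $B$. For a bounded stopping time $T$, viewed as a functional of the path, we deduce that
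\[
\mathbb E\big[1-\delta_b(f_T)\big]=\mathbb E\,U(B_T,T)\ge U(0,0)=1-\delta_b(f).
\]
This is (i).

For (ii), we note two continuity properties. First, $A_b(f)$ is upper semicontinuous in $(b,f)$, being an infimum of continuous functions. Second, $N_b(f)$ is continuous in $(b,f)$. Since $\|\lambda_b(f)\|_q\le\|f\|_p$, it is enough to check continuity in $b$ for $f\in C_c$. For each integer $k\ge1$, the moment $\tau(|\lambda_b(f)|^{2k})$ is the squared $L^2$ norm of an alternating $k$-fold convolution of $f$ and $\overline{f(-\cdot)}$, so it is continuous in $b$. Approximating $s^{q/2-1}$ uniformly on $[0,\|f\|_1^2]$ by polynomials, we write $N_b(f)$ as a uniform limit of linear combinations of these moments.

Almost surely, $\zeta_t:=Y_t/t\to\zeta$, and $f_t$ is a multiple of $fe^{-t(x_1-\zeta_t)^2/2p}$. Let $M_t=\diag(\sqrt{p/2t},1,\dots,1)$. Since $(xy)_1=x_1+y_1$, we have $f_t=\theta_th_t$ for a frame $\theta_t=(a_t,\zeta_te_1,0,M_t)$, where
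\[
h_t(x)=e^{-x_1^2/4}\,\big(\lambda(-\zeta_te_1)f\big)(M_tx).
\]
Write $x=(x_1,x')$ and put $f'(x')=(\lambda(-\zeta e_1)f)(0,x')$. This function is almost surely nonzero, because $f$ does not vanish identically on $\{x_1=\zeta\}$. By dominated convergence, $h_t\to h_\infty:=e^{-x_1^2/4}f'(x')$ in $L^p$. Also $b_{\theta_t}\to b_\infty$, the product of the zero structure on $\R$ with $b'$. For this product, both sides of \eqref{HY} factor, so $\delta_{b_\infty}(h_\infty)=\delta_{b'}(f')$. Extending frames trivially to the first variable gives $A_{b_\infty}(h_\infty)\le A_{b'}(f')$. Now (ii) follows from \eqref{invariance} and the two continuity properties.
\end{proof}

\section{Gaussians of small curvature}

Here we prove Proposition~\ref{Expansion}, by comparing $\lambda(\gamma_t)$ with a heat semigroup, whose powers are explicit. Assume that $|b|\le1$. On Schwartz functions, define the skew-symmetric operators
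\[
X_j=\frac d{ds}\Big|_{s=0}\lambda(se_j)=-V_j(y)\cdot\nabla+i\beta_j(y),
\]
where $(V_j,\beta_j)$ is the derivative of $(se_j,0)(y,0)$ at $s=0$. The Baker--Campbell--Hausdorff formula gives
\begin{equation}\label{fields}
V_j=e_j-\tfrac12[y,e_j]+O(|b|^2),\qquad\beta_j=-\tfrac12\omega(y,e_j)+O(|b|^2).
\end{equation}
The errors are polynomials in $y$ of bounded degree that vanish at $0$ and have coefficients of the indicated size. Moreover, $\sum_jy_jV_j(y)=y$.

Let $L=-\sum_jX_j^2$ and let $\LL$ be its Friedrichs extension. It commutes with the twisted right translations, which generate the commutant of $\M$, so it is affiliated with $\M$. For Schwartz $h$, we have $\LL\lambda(h)=\lambda(Lh)$.

We first need a trace bound that is uniform in $b$. Let $P$ be the spectral projection of $\LL$ onto $[0,\rho]$, and let $s=1/(8d\rho)$. From $\|\lambda(x)\psi-\psi\|_2\le|x|\,\|\LL^{1/2}\psi\|_2$ we get $\|(\lambda(\gamma_s)-1)P\|_\infty\le\sqrt{2ds\rho}=1/2$. Hence $P\le4P\lambda(\gamma_s)^2P$, and
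\[
\tau(P)\le4\|\gamma_s\|_2^2=C\rho^{d/2}.
\]
It follows that $\|(1+\LL)^{-d}\|_1\le C$, and so
\begin{equation}\label{traceclass}
\|e^{-t\LL}\|_1\le Ct^{-d/2},\qquad\|\lambda(h)\|_1\le C\|(1+L)^dh\|_{L^1}.
\end{equation}
Also $\tau(\lambda(h))=\lim_{s\to0}\tau(\lambda(\gamma_s)\lambda(h))=h(0)$ for Schwartz $h$.

Next, let $R_s=(\partial_s+L)\gamma_s=(L+\Delta)\gamma_s$. The function $R_1/\gamma$ is a polynomial in $y$ and $b$ that vanishes at $b=0$. Put $E_j=\frac12[y,e_j]\cdot\nabla-\frac i2\omega(y,e_j)$. This operator commutes with $\partial_j$, and $\sum_jy_jE_j=0$. By \eqref{fields}, the part of $R_1$ that is linear in $b$ is
\[
2\sum_jE_j\partial_j\gamma=-\sum_jE_j(y_j\gamma)=-\tfrac12(\tr\ad_y)\gamma=0 .
\]
So the coefficients of $R_1/\gamma$ are $O(|b|^2)$. By scaling, $R_s(y)=s^{-1-d/2}\tilde R_1(y/\sqrt s)$, where $\tilde R_1$ is formed with the structure $(\sqrt s\,c,s\omega)$. With $t_0=\min\{1,\alpha\}$, this and \eqref{traceclass} give
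\begin{equation}\label{residual}
\|\lambda(R_s)\|_\infty\le C|b|^2\quad(0<s\le q),\qquad\|\lambda(R_s)\|_1\le C|b|^2\quad(t_0/2\le s\le q).
\end{equation}
We insert these bounds in Duhamel's formula
\begin{equation}\label{duhamel}
\lambda(\gamma_t)-e^{-t\LL}=\int_0^te^{-(t-s)\LL}\lambda(R_s)\,ds .
\end{equation}
For the trace norm, we split the integral at $t/2$ and use \eqref{traceclass} on the first half. The result is
\begin{equation}\label{close}
\|\lambda(\gamma_t)-e^{-t\LL}\|_r\le C|b|^2,
\end{equation}
valid for $r=\infty$ when $0<t\le q$, and for all $r\in[1,\infty]$ when $t_0\le t\le q$.

\begin{proof}[Proof of Proposition~\ref{Expansion}]
The regularity of $N_b$ follows from Lemma~\ref{Operators}. Let $u=e^{-\LL}$, so that $u^t=e^{-t\LL}$. Since $\alpha/q+1/q=1/2$, H\"older's inequality and \eqref{close} with $t=\alpha$ give
\[
|\mathcal H_u(\lambda(\phi))-H_b(\phi)|\le C|b|^2\|\phi\|_p^2 .
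\]
We also have $\|\lambda(h)-u\|_q\le\|h-\gamma\|_p+C|b|^2$. Thus \eqref{hessian} implies \eqref{second}.

Estimate \eqref{hessian}, with $0$ in place of $u$, shows that $0\le N''(w)[v]\le C\|v\|_q^2$ for $w$ in a bounded subset of $L^q(\M)$. So $N'$ is Lipschitz on such sets. Using \eqref{close} with $t=1$ and then with $t=q-1$, we find
\begin{align*}
N_b'(\gamma)[\phi]&=q\re\tau(u^{q-1}\lambda(\phi))+O(|b|^2\|\phi\|_p)\\
&=q\re\int\gamma_{q-1}\phi+O(|b|^2\|\phi\|_p),
\end{align*}
which is \eqref{first}.

It remains to prove \eqref{value}. Let $I(s)=\re\tau(e^{-(q-s)\LL}\lambda(R_s))$. Taylor's formula at $u$, together with \eqref{duhamel} for $t=q$ and $t=1$, gives
\begin{equation}\label{Ngamma}
\begin{split}
N_b(\gamma)&=\tau(u^q)+q\re\tau\big(u^{q-1}(\lambda(\gamma)-u)\big)+O(|b|^4)\\
&=N_0-\int_0^qI(s)\,ds+q\int_0^1I(s)\,ds+O(|b|^4).
\end{split}
\end{equation}
By \eqref{residual} and \eqref{close}, used separately for $s\le q/2$ and $s\ge q/2$, we have $I(s)=\re\int\gamma_{q-s}R_s+O(|b|^4)$ uniformly in $s$. Put $W_j=V_j\cdot y-y_j$. Then $\sum_jy_jW_j=0$ and
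\[
X_j\gamma_s=\Big(\frac{y_j+W_j}{2s}+i\beta_j\Big)\gamma_s .
\]
Moreover $\gamma_s\gamma_{q-s}=N_0\gamma_\sigma$, where $\sigma=s(q-s)/q$. Integrating by parts, we obtain
\[
\re\int\gamma_{q-s}R_s=N_0\int\sum_j\Big(\frac{W_j^2}{4q\sigma}+\beta_j^2\Big)\gamma_\sigma\,dy .
\]
If $Z$ is a standard normal vector and $G$ is a nilpotent matrix, then
\[
\mathbb E(Z\cdot GZ)^2=(\tr G)^2+\tr G^2+\tr G^TG=\tr G^TG .
\]
We apply this to $G=\ad_{e_j}$. Since $\gamma_\sigma$ has covariance $2\sigma$ times the identity, \eqref{fields} gives
\[
I(s)=\frac{N_0\,\sigma}{4q}\big(|c|^2+2q|\omega|^2\big)+O(|b|^3).
\]
Finally, $\int_0^q\sigma\,ds-q\int_0^1\sigma\,ds=(q-1)(q-2)/6$. So \eqref{Ngamma} becomes
\[
\frac{N_b(\gamma)}{N_0}=1-\frac{(q-1)(q-2)}{24q}\big(|c|^2+2q|\omega|^2\big)+O(|b|^3).
\]
Since $\delta_b(\gamma)=1-(N_b(\gamma)/N_0)^{p/q}$, this is \eqref{value}.
\end{proof}

\section{Clarkson-type inequalities for operators}\label{sec:operators}

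We finish with the proof of Lemma~\ref{Operators}. It uses the following theorem of Ricard \cite{Ricard}. For $1\le r,s<\infty$, the Mazur map $x=v|x|\mapsto v|x|^{r/s}$, defined through the polar decomposition, is H\"older continuous of order $\min\{1,r/s\}$ from the unit ball of $L^r(\M)$ to $L^s(\M)$. The constant does not depend on $\M$.

Give $M_2(\M)$ the trace $\tilde\tau=\frac12\tr\otimes\tau$, and for $w\in\E$ set
\[
\tilde w=\begin{pmatrix}0&w\\ w^*&0\end{pmatrix},\qquad\text{so that}\qquad N(w)=\tilde\tau(|\tilde w|^q).
\]
Left and right multiplication by $\tilde w$ are commuting self-adjoint operators on $L^2(\tilde\tau)$. For a continuous function $k(x,y)$, let $k_w$ denote $k$ applied to this pair. Let $F(x)=|x|^{q-2}x$ and $m(x,y)=(F(x)-F(y))/(x-y)$, extended continuously to the diagonal. Then
\begin{equation}\label{derivatives}
N'(w)[v]=q\,\tilde\tau(F(\tilde w)\tilde v),\qquad N''(w)[v]=q\,\langle m_w\tilde v,\tilde v\rangle .
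\end{equation}
Indeed, the analogous formulas are algebraic identities when $|x|^q$ is replaced by a polynomial $\Phi$ with $\Phi(0)=\Phi'(0)=0$. The functional and its two derivatives are then bounded by $\sup|\Phi''|$ times $\|w\|_2^2$, $\|w\|_2\|v\|_2$ and $\|v\|_2^2$, where the supremum is over $|x|\le\|w\|_\infty$. As $q>2$, the function $|x|^q$ is a $C^2$ limit of such polynomials on every bounded interval. This proves \eqref{derivatives} and shows that $N$ is $C^2$. Convexity and the formula for $N'(u)$ follow.

To prove \eqref{complexconvex}, let $J=\diag(1,-1)$. Then $\widetilde{iv}=iJ\tilde v$ and $J\tilde w=-\tilde wJ$. Hence the left-hand side of \eqref{complexconvex} equals $q\langle k_w\tilde v,\tilde v\rangle$, where
\[
k(x,y)=m(x,y)-(p-1)\,m(-x,y).
\]
For $x,y>0$ with $x/y=e^{2s}$, we have
\[
\frac{m(x,y)}{m(-x,y)}=\frac{\tanh((q-1)s)}{\tanh s}\in[1,q-1].
\]
Since $m(-x,-y)=m(x,y)$ and $(p-1)(q-1)=1$, it follows that $k\ge0$ on $\R^2$. Also $k(x,x)=(q-p)|x|^{q-2}$, so $k_w\tilde w=(q-p)F(\tilde w)$. The Cauchy--Schwarz inequality for the positive operator $k_w$ gives
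\[
\langle k_w\tilde v,\tilde v\rangle\ge\frac{\langle k_w\tilde w,\tilde v\rangle^2}{\langle k_w\tilde w,\tilde w\rangle}=(q-p)\frac{\tilde\tau(F(\tilde w)\tilde v)^2}{N(w)},
\]
which is \eqref{complexconvex}.

To prove \eqref{hessian}, let $P_0(x)=|x|^\alpha$ and $P_1(x)=\operatorname{sgn}(x)|x|^\alpha$. We claim that, for large $K$,
\begin{equation}\label{pointwise}
m(x,y)\le\frac q4\big(P_0(x)^2+P_0(y)^2\big)+\frac{q-2}2P_1(x)P_1(y)+K\big(P_0(x)-P_0(y)\big)^2 .
\end{equation}
By homogeneity, it suffices to check this on the unit circle. For $K=0$, the two sides agree at the four points where $x=\pm y$. They are smooth near these points and invariant under the reflections in the lines $x=\pm y$, so their difference vanishes there to second order. The function $P_0(x)-P_0(y)$ has simple zeros at these points and no other zeros. This proves \eqref{pointwise}.

Writing $P_i=P_i(\tilde w)$, we deduce from \eqref{derivatives} and \eqref{pointwise} that
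\[
\frac1qN''(w)[v]\le\frac q4\big(\|P_0\tilde v\|_2^2+\|\tilde vP_0\|_2^2\big)+\frac{q-2}2\,\tilde\tau\big((P_1\tilde v)^2\big)+K\|P_0\tilde v-\tilde vP_0\|_2^2 .
\]
When $w=u\ge0$, we have $P_0=\diag(u^\alpha,u^\alpha)$ and $P_1=\widetilde{u^\alpha}$, and the right-hand side equals $\mathcal H_u(v)$. Now $P_1(\tilde w)$ is the image of $\tilde w$ under the Mazur map from $L^q$ to $L^{q/\alpha}$, and $P_0(\tilde w)$ is the square of its image under the Mazur map from $L^q$ to $L^{2q/\alpha}$. By Ricard's theorem and H\"older's inequality,
\[
\|P_i(\tilde w)-P_i(\tilde u)\|_{q/\alpha}\le C(p,R)\|w-u\|_q^\eta,\qquad\eta=\min\{1,\alpha/2\}.
\]
Since $\alpha/q+1/q=1/2$, replacing $w$ by $u$ in the right-hand side above changes it by at most $C(p,R)\|w-u\|_q^\eta\|v\|_q^2$. This gives \eqref{hessian} and completes the proof of Lemma~\ref{Operators}.

\begin{thebibliography}{CMMP19}

\bibitem[AF26]{AmmariFigalli} B. Ammari and A. Figalli. Quantitative stability without optimizers: sharp Gaussian approximation for Brascamp--Lieb inequalities. arXiv:2612.02326.

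\bibitem[Bab61]{Babenko} K. I. Babenko. An inequality in the theory of Fourier integrals. \emph{Izv. Akad. Nauk SSSR Ser. Mat.} 25 (1961).

\bibitem[BC26]{BennettChrist} J. Bennett and M. Christ. Remarks on Gaussian-stability for Brascamp--Lieb inequalities. arXiv:2601.05551.

\bibitem[BE91]{BianchiEgnell} G. Bianchi and H. Egnell. A note on the Sobolev inequality. \emph{J. Funct. Anal.} 100 (1991).

\bibitem[Bec75]{Beckner} W. Beckner. Inequalities in Fourier analysis. \emph{Ann. of Math.} 102 (1975).

\bibitem[Chr14]{ChristHY} M. Christ. A sharpened Hausdorff--Young inequality. arXiv:1406.1210.

\bibitem[Chr17a]{ChristHeis} M. Christ. On Young's inequality for Heisenberg groups. arXiv:1706.02005.

\bibitem[Chr17b]{ChristRS} M. Christ. A sharpened Riesz--Sobolev inequality. arXiv:1706.02007.

\bibitem[CMMP19]{CMMP} M. G. Cowling, A. Martini, D. M\"uller, and J. Parcet. The Hausdorff--Young inequality on Lie groups. \emph{Math. Ann.} 375 (2019).

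\bibitem[DEFFL25]{DEFFL} J. Dolbeault, M. J. Esteban, A. Figalli, R. L. Frank, and M. Loss. Sharp stability for Sobolev and log-Sobolev inequalities, with optimal dimensional dependence. \emph{Camb. J. Math.} 13 (2025).

\bibitem[Eld13]{Eldan} R. Eldan. Thin shell implies spectral gap up to polylog via a stochastic localization scheme. \emph{Geom. Funct. Anal.} 23 (2013).

\bibitem[FZ22]{FigalliZhang} A. Figalli and Y. R.-Y. Zhang. Sharp gradient stability for the Sobolev inequality. \emph{Duke Math. J.} 171 (2022).

\bibitem[HS21]{HyndSeuffert} R. Hynd and F. Seuffert. Extremal functions for Morrey's inequality. \emph{Arch. Ration. Mech. Anal.} 241 (2021).

\bibitem[Jan97]{Janson} S. Janson. On complex hypercontractivity. \emph{J. Funct. Anal.} 151 (1997).

\bibitem[KR78]{KleinRusso} A. Klein and B. Russo. Sharp inequalities for Weyl operators and Heisenberg groups. \emph{Math. Ann.} 235 (1978).

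\bibitem[Kun58]{Kunze} R. A. Kunze. $L_p$ Fourier transforms on locally compact unimodular groups. \emph{Trans. Amer. Math. Soc.} 89 (1958).

\bibitem[Lie90]{Lieb} E. H. Lieb. Gaussian kernels have only Gaussian maximizers. \emph{Invent. Math.} 102 (1990).

\bibitem[Neu20]{Neumayer} R. Neumayer. A note on strong-form stability for the Sobolev inequality. \emph{Calc. Var. Partial Differential Equations} 59 (2020).

\bibitem[O'N18]{ONeill1} K. O'Neill. A sharpened inequality for twisted convolution. arXiv:1810.02050.

\bibitem[O'N21]{ONeill2} K. O'Neill. A quantitative stability theorem for convolution on the Heisenberg group. \emph{Rev. Mat. Iberoam.} 37 (2021).

\bibitem[PX03]{PisierXu} G. Pisier and Q. Xu. Non-commutative $L^p$-spaces. In \emph{Handbook of the geometry of Banach spaces}, Vol. 2. North-Holland, 2003.

\bibitem[QX26]{QiuXiong} H. Qiu and X. Xiong. Noncommutative sharp Hausdorff--Young inequality. arXiv:2609.10424.

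\bibitem[Ric15]{Ricard} \'E. Ricard. H\"older estimates for the noncommutative Mazur maps. \emph{Arch. Math.} 104 (2015).

\bibitem[WY26]{WuYang} J. Wu and F. Yang. Sharp Hausdorff--Young inequalities for solvable and semisimple Lie groups. arXiv:2611.02597.

\end{thebibliography}

\end{document}
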